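\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\cin}{c_{\mathrm{in}}}
\newcommand{\cout}{c_{\mathrm{out}}}
\newcommand{\cehz}{c_{\mathrm{EHZ}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{maincor}{\sc Corollary}
\newtheorem{mainprop}{\sc Proposition}
\newtheorem*{question}{\sc Question}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}

\begin{document}

\title{On the Gromov width of convex bodies\\ in high dimension}
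\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that any two normalized symplectic capacities of a convex body in $\R^{2n}$ differ by a factor of at most $n^{2/3}$, up to a power of $\log n$. No symmetry is assumed. This goes below the barrier of order $n$ which applies to linear embeddings of balls, and to every argument that passes through a centrally symmetric subset. The proof has two parts: (i) if the projection of a convex body along some Lagrangian subspace is centrally symmetric, then its Gromov width is at least $1/20$ of its Ekeland--Hofer--Zehnder capacity; (ii) every convex body contains one of this kind, with the stated loss of capacity. Part (i) gives a dimension-free bound for all convex bodies that are invariant under a linear anti-symplectic involution.
\end{abstract}

\section*{Introduction}

\subsection*{Symplectic capacities of convex bodies}

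Let $\R^{2n}$ carry the symplectic form $\omega_0=\sum_j \di x_j\wedge \di y_j$. A normalized symplectic capacity is a function of open subsets of $\R^{2n}$ which is monotone under symplectic embeddings, is $2$-homogeneous under dilations, and equals $\pi$ both on the unit ball $B^{2n}$ and on the cylinder $Z=B^2\times\R^{2n-2}$. The smallest and the largest ones are the Gromov width and the cylindrical capacity,
\[
\begin{split}
\cin(A)&:=\sup\{\pi r^2 \mid rB^{2n} \mbox{ embeds symplectically into } A\},\\
\cout(A)&:=\inf\{\pi r^2 \mid A \mbox{ embeds symplectically into } rZ\}.
\end{split}
\]
A convex body is a compact convex set with non-empty interior, and its capacity is that of its interior. On convex bodies, the Ekeland--Hofer and the Hofer--Zehnder capacities have a common value $\cehz$. When the boundary is smooth, this is the least action of a closed characteristic.

It was long conjectured that $\cin=\cout$ on convex bodies. This would have implied Viterbo's conjecture \cite{vit00} that $c(K)^n\leq n!\,\vol(K)$ for every normalized capacity $c$. From the local systolic maximality of Zoll contact forms, Abbondandolo and Benedetti \cite{ab23} obtained Viterbo's inequality in a $C^3$-neighborhood of the ball, where they also showed that $\cehz=\cout$. With Edtmair \cite{abe25}, they later proved that $\cin=\cout$ in a $C^2$-neighborhood. Far from the ball both conjectures fail, as Haim-Kislev and Ostrover \cite{hko24} showed with a Lagrangian product of two pentagons.

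The counterexample leaves open the asymptotic form of the problem, which appears in \cite[Problem 1.4]{her98}, \cite[Problem 8]{chls07}, \cite[Section 5]{ost14} and \cite{go16}.

\begin{question}
How large can $\cout(K)/\cin(K)$ be for a convex body $K\subset\R^{2n}$? Is it bounded independently of $n$?
\end{question}

Viterbo \cite{vit00} obtained the bound $4n^2$ from the John ellipsoid. Artstein-Avidan, Milman and Ostrover \cite{amo08} proved that his inequality holds up to a factor $C^n$, as a dimension-free bound would predict. For centrally symmetric bodies, Gluskin and Ostrover \cite{go16} proved that $\cout\leq 4\,\cehz$. The hard part of the question is the construction of large balls. Here a recent advance is the theorem of OpenAI \cite{oai26} that the Lagrangian product of a centrally symmetric convex body and its polar has Gromov width $4$. It implies that all normalized capacities agree on Lagrangian products of two centrally symmetric bodies \cite{slp26}.

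Without symmetry there is a natural barrier of order $n$. Let $\Delta=\{x\in\R^n\mid x_j\geq0,\ \sum_j x_j\leq 1\}$. The Lagrangian product $\Delta\times[0,1]^n$ has Gromov width $1$, see \cite{lms13}. The center of a centrally symmetric subset of it has a coordinate $x_j\leq 1/n$, so this subset lies in $\{0\leq x_j\leq 2/n,\ 0\leq y_j\leq1\}$ and all its capacities are at most $2/n$. Thus neither linear embeddings nor any result about centrally symmetric subsets can give a bound of order $o(n)$. To our knowledge, no such bound was known.

\subsection*{The main results}

Throughout the paper, $C$ denotes a universal positive constant whose value may change from line to line.

\begin{mainthm}[Sublinear equivalence of capacities]
\label{main1}
There is a universal constant $\alpha$ such that every convex body $K\subset\R^{2n}$ satisfies
\[
\cout(K)\leq C\,n^{2/3}\log^{\alpha}(2n)\;\cin(K).
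\]
\end{mainthm}

We do not obtain a dimension-free bound for all convex bodies, and that part of the Question remains open. We do obtain one for $\cehz/\cin$ under a hypothesis which is much weaker than central symmetry. This is our second main result, and Theorem \ref{main1} rests on it.

\begin{mainthm}[Bodies with a symmetric Lagrangian projection]
\label{main2}
Let $K\subset\R^{2n}$ be a convex body. Assume that its image in $\R^{2n}/L$ is centrally symmetric for some Lagrangian subspace $L$. Then
\[
\cehz(K)\leq 20\,\cin(K).
\]
\end{mainthm}

The hypothesis says nothing about the shape of the fibers of the projection. It holds for $\Delta\times[0,1]^n$, and of course for centrally symmetric bodies. The proof has two steps. We first show that the isoperimetric inequality which characterizes $\cehz(K)$ produces a large Lagrangian graph in $K$, by solving a Hamilton--Jacobi inequality. The shear along this graph places a Lagrangian product with one symmetric factor inside $K$. We then embed a ball into this product, by a one-sided variant of the construction of \cite{oai26}.

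To reach an arbitrary convex body, we cut it down until one of its Lagrangian projections is symmetric. For a subspace $E\subset\R^{2n}$ and an interior point $z_0$ of $K$, set
\[
K(E,z_0):=K\cap(2z_0-K+E).
\]
This is a convex body, and the set $K(E,z_0)+E=(K+E)\cap(2z_0-K+E)$ is symmetric about $z_0$. If $E$ is isotropic, Theorem \ref{main2} applies to $K(E,z_0)$ with any Lagrangian subspace containing $E$. The next two propositions choose $E$ and $z_0$.

In both of them, $\langle\cdot,\cdot\rangle$ is an arbitrary scalar product on $\R^{2n}$, unrelated to $\omega_0$, and orthogonal complements and distances refer to it. We denote by $g$ a standard Gaussian vector for this scalar product. If $K$ has the origin in its interior, we set
\[
h_K(\eta):=\max_{z\in K}\langle z,\eta\rangle,\qquad K^\circ:=\{h_K\leq 1\},\qquad w(K):=\E\,h_K(g).
\]

\begin{mainprop}[Isotropic subspaces in general position]
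\label{mainprop1}
Let $K\subset \R^{2n}$ be a convex body with the origin in its interior, and let $1\leq k\leq n$. There are an isotropic subspace $E$ and a subspace $G$ of dimension at most $k$ such that
\[
\dist(\eta,G)\leq C\,\frac{w(K^\circ)}{\sqrt k}\,h_K(-\eta)\qquad\forall\,\eta\in E^\perp .
\]
\end{mainprop}

\begin{mainprop}[The cost of a symmetric projection]
\label{mainprop2}
Let $K\subset \R^{2n}$ be a convex body with the origin in its interior. Let $E,G$ be subspaces and let $\rho>0$ be such that
\[
\dist(\eta,G)\leq\rho\,h_K(-\eta)\qquad\forall\,\eta\in E^\perp .
\]
Set $m_0:=1+\dim G+\rho\,w(K)$. Then there is an interior point $z_0$ of $K$ such that
\[
\cehz(K)\leq C\,m_0\log(2nm_0)\;\cehz\bigl(K(E,z_0)\bigr).
\]
\end{mainprop}

The exponent $2/3$ arises as follows. By results of E.~Milman \cite{mil15} and of Bizeul and Klartag \cite{bk25}, the origin and the scalar product can be chosen so that $w(K)w(K^\circ)$ is at most of order $n$, up to logarithms. Then $m_0$ is at most of order $k+n/\sqrt k$, which is smallest for $k=n^{2/3}$. Theorem \ref{main2} now bounds $\cehz(K)$ by $\cin(K)$, and the passage from $\cehz$ to $\cout$ costs one more logarithm. The details are in Section \ref{finalsec}.

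Proposition \ref{mainprop2} is proved by superposing randomly chosen short loops of the bodies $K(E,z_0)$, with varying $z_0$. The sum of $m$ such loops encloses $m$ times the area on average. A sampling estimate shows that for $m$ slightly larger than $m_0$ its length with respect to $K$ is only of order $m$.

\subsection*{Two applications of Theorem \ref{main2}}

\paragraph{Reversible systems.} The fixed space $L$ of a linear anti-symplectic involution is Lagrangian, and the involution induces $-\mathrm{id}$ on $\R^{2n}/L$. Hence Theorem \ref{main2} has the following consequence.

\begin{maincor}
\label{cor1}
If the convex body $K\subset\R^{2n}$ is invariant under a linear anti-symplectic involution, then $\cehz(K)\leq20\,\cin(K)$.\hfill\qed
\end{maincor}

This covers the compact sublevels of convex Hamiltonians with $H(x,-y)=H(x,y)$, such as $\frac12|y|^2+V(x)$ with $V$ convex. The pentagon product of \cite{hko24} also has an anti-symplectic reflection, so the constant $20$ cannot be replaced by $1$.

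\paragraph{Capacity and circumradius.} The ratio $\cehz/\cin$ can be large only if the body is much more extended than its capacity requires.

\begin{maincor}
\label{cor2}
If the convex body $K\subset\R^{2n}$ lies in a Euclidean ball of radius $R$, then
\[
\cehz(K)^3\leq C\,R^4\,\cin(K).
\]
\end{maincor}

\numberwithin{equation}{section}

\section{Lengths and actions of curves}
\label{lengthsec}

We write points of $\R^{2n}=\R^n\times\R^n$ as $z=(x,y)$, so that $\omega_0(z,z')=x\cdot y'-y\cdot x'$. All curves are Lipschitz. For a convex body $K$, a vector $v$ and a curve $\gamma$ we set
\[
|v|_K:=\max_{z\in K}\omega_0(z,v),\qquad \ell_K(\gamma):=\int|\gamma'(t)|_K\,\di t,\qquad A(\gamma):=-\int_\gamma y\cdot\di x .
\]
The function $|\cdot|_K$ is sublinear, but not even in general. If $\gamma$ is closed, then $\ell_K(\gamma)$ is unchanged by translations of $K$, and $A(\gamma)=\frac12\int\omega_0(\gamma,\gamma')\,\di t$. Clarke's dual principle, see \cite{cla79} and \cite{ao08}, can be stated as
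\begin{equation}
\label{clarke}
4\,\cehz(K)=\inf\{\ell_K(\gamma)^2\mid\gamma\mbox{ closed},\ A(\gamma)=1\}.
\end{equation}
Inscribing polygons shows that the infimum can be taken over closed polygons. The curve $t\mapsto-\gamma(-t)$ has the same length as $\gamma$ and the opposite action. Therefore
\begin{equation}
\label{isop}
|A(\gamma)|\leq\frac{\ell_K(\gamma)^2}{4\,\cehz(K)}\qquad\mbox{for every closed curve }\gamma.
\end{equation}

We need one comparison between $\cout$ and $\cehz$. It combines the linear cylinders of \cite{go16} with the usual dyadic bound for triangular truncation, see \cite{kp70}.

\begin{lem}
\label{loglem}
Every convex body $K\subset\R^{2n}$ satisfies $\cout(K)\leq C\log(2n)\,\cehz(K)$.
\end{lem}

\begin{proof}
Put the centroid of $K$ at the origin, so that $-K\subset2nK$. The norm $\|v\|:=|v|_K+|-v|_K$ then satisfies $\|v\|\leq(2n+1)|v|_K$. Let $\beta=\omega_0(u,v)$ be the maximum of $\omega_0$ on pairs of unit vectors for this norm. The linear functions $\omega_0(\cdot,u)$ and $\omega_0(\cdot,v)$ map $K$ to intervals of length $1$, and their Poisson bracket is $\pm\beta$. So in suitable linear symplectic coordinates $K$ lies in the product of $\R^{2n-2}$ and a rectangle of area $1/\beta$. This gives $\cout(K)\leq1/\beta$.

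Let $\gamma:[0,1]\to\R^{2n}$ be a closed curve with $|\gamma'|_K=1$ almost everywhere. For measurable $S\subset[0,1]$ set $v_S:=\int_S\gamma'\,\di t$. Since $-v_S=v_{[0,1]\setminus S}$, we have $\|v_S\|\leq1$. Denoting by $I^-$ and $I^+$ the left and the right half of an interval $I$, we have
\[
2A(\gamma)=\iint_{s<t}\omega_0(\gamma'(s),\gamma'(t))\,\di s\,\di t=\sum_{j\geq0}a_j,\qquad a_j:=\sum_I\omega_0(v_{I^-},v_{I^+}),
\]
where $I$ runs over the dyadic intervals of length $2^{-j}$. With independent random signs $\epsilon_I$,
\[
a_j=\E\,\omega_0\Bigl(\sum_I\epsilon_Iv_{I^-},\sum_I\epsilon_Iv_{I^+}\Bigr)\leq4\beta,
\]
because each of the two sums is a difference of two vectors $v_S$. Estimating each term separately, we also find $a_j\leq(2n+1)^22^{-j}\beta$. Summing the smaller of the two bounds gives $A(\gamma)\leq C\beta\log(2n)$. By (\ref{clarke}), $1/\beta\leq C\log(2n)\,\cehz(K)$.
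\end{proof}

\section{Balls in Lagrangian products}
\label{productsec}

The goal of this section is the following estimate, in which only one factor is symmetric.

\begin{prop}
\label{product}
Let $T\subset\R^n$ be a convex body with the origin in its interior, and let
\[
Y:=\{y\in\R^n\mid |x\cdot y|\leq1\ \ \forall x\in T\}.
\]
Then $\cin(T\times Y)\geq2$.
\end{prop}

We identify $\R^{2n}$ with $\C^n$ by $z=x+iy$, and normalize $\di\di^c$ by $\di\di^c|z|^2=\omega_0$. We shall use the following result from \cite[Section 2]{oai26}. It is proved by replacing the potential near the origin with a radial one and applying Moser's argument.

\begin{thm}[\cite{oai26}]
\label{holoball}
Let $\mathcal U\subset\C^n$ be an open neighborhood of $0$ and let $F$ be a holomorphic map from $\mathcal U$ to some $\C^m$. Assume that $F^{-1}(0)=\{0\}$, that $|F(z)|=O(|z|^k)$ for $z\to0$ with an integer $k\geq1$, and that $\{|F|^2\leq s\}$ is a compact subset of $\mathcal U$ for every $0<s<1$. Then every ball of capacity less than $\pi k$ embeds symplectically into
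\[
\bigl(\{|F|^2<1\},\ \di\di^c(|z|^2+|F|^2)\bigr).
\]
\end{thm}

The way we turn this manifold into a subset of a Lagrangian product is also taken from \cite{oai26}. The difference lies in the planar model. In \cite{oai26} it is a symmetric lens, which leads to coefficients of both signs. We need coefficients that are almost non-negative.

Fix $0<\delta<1/2$ and write $\zeta=s+it\in\C$. Set $\varphi(\zeta):=e^\zeta-1$, and choose $R\geq1$ so large that
\begin{equation}
\label{chooseR}
|\varphi(\zeta)|>e^{-\delta}\quad\mbox{and}\quad|\varphi'(\zeta)/\varphi(\zeta)|\leq\delta/2\qquad\mbox{if }s\leq1-R .
\end{equation}
Define
\[
\psi(\zeta):=\varphi(\zeta)e^{-\delta(\zeta+R)},\qquad D:=\{|t|<\pi/2,\ -R-1<s<\log(2\cos t)\},
\]
and $u_k:=|\varphi|^{2k}+|\psi|^{2k}$. The domain $D$ is bounded and contains $0$, which is the only zero of $\varphi$ in $D$. We have $|\varphi|<1$ in $D$. On the curved part of $\partial D$ we have $|\varphi|=1$, and on the straight part $|\psi|>1$. So $u_k\geq1$ on $\partial D$.

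\begin{lem}
\label{planar}
There are smooth functions $\mu_k:\C\to\R$, non-decreasing in $s$, and numbers $\epsilon_k\to0$, such that $\di\mu_k\wedge\di t=\di\di^cu_k$ and
\[
-3\delta k\,u_k-\epsilon_k\leq\mu_k\leq(1+\delta)k\,u_k+\epsilon_k\qquad\mbox{on }D.
\]
\end{lem}

\begin{proof}
Set $\mu_k:=I+J$, where
\[
I(s+it):=\int_{-R-1}^s|(\varphi^k)'(\sigma+it)|^2\,\di\sigma,\qquad J(s+it):=\int_{1-R}^s|(\psi^k)'(\sigma+it)|^2\,\di\sigma .
\]
Only the bounds need a proof. Let $s+it\in D$. Below, $o(1)$ is uniform on $D$ as $k\to\infty$.

Clearly $I\geq0$. With $r=e^\sigma$ and $a=\cos t$ we have
\[
|\varphi|^2=1-r(2a-r),\qquad|(\varphi^k)'|^2=k^2|\varphi|^{2k-2}r^2,\qquad\partial_\sigma|\varphi|^{2k}=2k|\varphi|^{2k-2}r(r-a).
\]
Where $r<(2-\delta)a$, we have $|\varphi|^2\leq1-\delta r^2/2\leq1-\delta e^{-2R-2}/2$, so this part of the integral is $o(1)$. The rest of the domain of integration is empty or an interval ending at $s$. On it $r\leq2(1+\delta)(r-a)$, and hence $|(\varphi^k)'|^2\leq(1+\delta)k\,\partial_\sigma|\varphi|^{2k}$. We conclude that
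\[
0\leq I\leq(1+\delta)k|\varphi|^{2k}+o(1).
\]

If $s\geq1-R$, the segment of integration for $J$ lies in $D$ and $|\psi|\leq e^{-\delta}$ on it, so $J=o(1)$. If $s<1-R$, then $J\leq0$, and (\ref{chooseR}) gives $|\psi'/\psi+\delta|\leq\delta/2$ on the segment. It follows that $|\psi'/\psi|^2\leq-\frac92\delta\,\mathrm{Re}(\psi'/\psi)$, and therefore
\[
|(\psi^k)'|^2=k^2|\psi|^{2k}|\psi'/\psi|^2\leq-\tfrac94\,\delta k\,\partial_\sigma|\psi|^{2k}.
\]
Integrating from $s$ to $1-R$, we get $-J\leq3\delta k|\psi|^{2k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
Fix $\epsilon>0$. Choose $b_1,\dots,b_N\in T$ whose convex hull contains $T/(1+\epsilon)$. Let $\|\cdot\|_T$ be the gauge function of $T$, set $a:=\max_j\|-b_j\|_T$, and choose $0<\delta<1/2$ with $(1+3a)\delta<\epsilon$. With the corresponding $D$, $\varphi$ and $\psi$, define
\[
\mathcal U:=\{z\in\C^n\mid b_j\cdot z\in D\ \ \forall j\},\qquad F(z):=\bigl(\varphi(b_j\cdot z)^k,\psi(b_j\cdot z)^k\bigr)_{j=1,\dots,N}.
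\]
Since the vectors $b_j$ span $\R^n$, the open set $\mathcal U$ is bounded and $F$ vanishes in $\mathcal U$ only at $0$, to order $k$. Moreover, $|F(z)|^2=\sum_ju_k(b_j\cdot z)$ is at least $1$ on $\partial\mathcal U$. So Theorem \ref{holoball} applies.

Consider the map
\[
\Phi(x+iy):=\Bigl(x+\sum_j\mu_k(b_j\cdot z)\,b_j,\ y\Bigr).
\]
It satisfies
\[
\Phi^*\omega_0=\omega_0+\sum_j\di\bigl(\mu_k(b_j\cdot z)\bigr)\wedge\di(b_j\cdot y)=\di\di^c(|z|^2+|F|^2).
\]
Let $X(x,y)$ be its first component. The monotonicity of $\mu_k$ gives
\[
(X(x,y)-X(x',y))\cdot(x-x')\geq|x-x'|^2 .
\]
So $\Phi$ is injective, and hence a symplectic embedding.

Let $z\in\mathcal U$ with $|F(z)|<1$. Then $|b_j\cdot y|<\pi/2$ for all $j$, so $y\in\frac\pi2(1+\epsilon)Y$. Treating positive and negative coefficients separately, Lemma \ref{planar} gives
\[
\|X\|_T\leq\|x\|_T+(1+\delta)k+3a\delta k+N(1+a)\epsilon_k .
\]
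As $\mathcal U$ is bounded and does not depend on $k$, the right-hand side is less than $(1+\epsilon)k$ for large $k$. Thus
\[
\pi k\leq\cin\bigl((1+\epsilon)kT\times\tfrac\pi2(1+\epsilon)Y\bigr)=\tfrac\pi2(1+\epsilon)^2k\;\cin(T\times Y),
\]
and we let $\epsilon$ tend to zero.
\end{proof}

\section{Lagrangian graphs in convex bodies}
\label{graphsec}

Here we prove Theorem \ref{main2}. After a linear symplectic change of coordinates, $L=\R^n\times\{0\}$. The projection $U$ of $K$ to the $y$-coordinates is centrally symmetric, and its center is the image of an interior point of $K$. We move this point to the origin, so that $U=-U$. Set
\[
c:=\cehz(K),\qquad\kappa:=c/10,\qquad T:=\{x\mid(x,0)\in K\},
\]
and let $Y$ be associated to $T$ as in Proposition \ref{product}. Both $\ell_K$ and $A$ are invariant under translations of curves along $L$.

The symmetry of $U$ is used only in the next lemma.

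\begin{lem}
\label{chord}
Every curve $\gamma$ with both endpoints in $L$ satisfies $|A(\gamma)|\leq\ell_K(\gamma)^2/c$.
\end{lem}

\begin{proof}
Let $v=(\xi,0)$ be the vector from the initial to the final point of $\gamma$. Since $|v|_K=\max_{y\in U}(-y\cdot\xi)$ and $U=-U$, we have $|-v|_K=|v|_K\leq\ell_K(\gamma)$. Closing $\gamma$ by a segment in $L$ leaves the action unchanged and at most doubles the length. Now apply (\ref{isop}).
\end{proof}

By cutting a curve into short arcs, we turn this quadratic inequality into a linear one.

\begin{lem}
\label{linisop}
The quantity $\ell_K(\gamma)-A(\gamma)$ is bounded from below on the set of all curves $\gamma$ in $\R^n\times\kappa Y$.
\end{lem}

\begin{proof}
For $\eta\in\kappa Y$, the function $(x,0)\mapsto x\cdot\eta$ is at most $\kappa$ on $K\cap L$. By the Hahn--Banach theorem it has a linear extension which is at most $\kappa$ on $K$. This means that $|(\xi,\eta)|_K\leq\kappa$ for some $\xi\in\R^n$. The same holds for $-\eta$.

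Cut $\gamma$ into consecutive arcs $\gamma_1,\dots,\gamma_N$ of length at most $3\kappa$, with $N\leq1+\ell_K(\gamma)/(3\kappa)$. Let $\eta_0,\dots,\eta_N$ be the $y$-coordinates of their endpoints. By the previous paragraph there are segments $\sigma_i$ from $L$ to $\{y=\eta_i\}$ and $\sigma_i'$ from $\{y=\eta_i\}$ to $L$, each of length at most $\kappa$. After translations along $L$, both $\sigma_{i-1},\gamma_i,\sigma_i'$ and $\sigma_i,\sigma_i'$ can be concatenated to curves with endpoints in $L$. Lemma \ref{chord} gives
\[
A(\sigma_{i-1})+A(\gamma_i)+A(\sigma_i')\leq25\kappa^2/c,\qquad|A(\sigma_i)+A(\sigma_i')|\leq4\kappa^2/c .
\]
Summing over $i$, we find
\[
A(\gamma)\leq29N\kappa^2/c+|A(\sigma_0)|+|A(\sigma_N')| .
\]
The first term is at most $3\kappa N\leq\ell_K(\gamma)+3\kappa$. The other two are bounded independently of $\gamma$, because the set $\{|\cdot|_K\leq\kappa\}$ is bounded.
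\end{proof}

A linear bound of this kind yields a Lagrangian graph. This is the mechanism behind the characterization of Ma\~n\'e's critical value in \cite{cipp98}.

\begin{prop}
\label{graph}
For every $0<\epsilon<1$ there is a smooth function $f$ on a neighborhood of $(1-\epsilon)\kappa Y$ such that $(\nabla f(y),y)\in K$ for all $y\in(1-\epsilon)\kappa Y$.
\end{prop}

\begin{proof}
For $y\in\kappa Y$, let $f_0(y)$ be the infimum of $\ell_K(\gamma)-A(\gamma)$ over all curves in $\R^n\times\kappa Y$ that start at the origin and end in $\R^n\times\{y\}$. It is finite by Lemma \ref{linisop}. Appending a segment to such a curve, we get
\[
f_0(y+t\eta)\leq f_0(y)+t\,|(\xi,\eta)|_K+t\,y\cdot\xi+\tfrac12t^2\,\eta\cdot\xi
\]
for all $\xi,\eta\in\R^n$ and $t>0$ with $y+t\eta\in\kappa Y$. The case $\xi=0$ shows that $f_0$ is Lipschitz. At an interior point $y$ where $f_0$ is differentiable, we divide by $t$ and let $t\to0$:
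\[
\omega_0\bigl((\nabla f_0(y),y),(\xi,\eta)\bigr)=\nabla f_0(y)\cdot\eta-y\cdot\xi\leq|(\xi,\eta)|_K\qquad\forall\,\xi,\eta .
\]
Since $K$ is closed and convex, this says that $(\nabla f_0(y),y)\in K$.

Let $f$ be the convolution of $f_0$ with an even smooth probability density of small support. Then $(\nabla f(y),y)$ is an average of points $(\nabla f_0(y'),y')$, so it lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $f$ be given by Proposition \ref{graph}. The shear
\[
(x,y)\mapsto\bigl(x+\tfrac12\nabla f(2y),\,y\bigr)=\tfrac12(2x,0)+\tfrac12\bigl(\nabla f(2y),2y\bigr)
\]
is a symplectic embedding, and by convexity it maps $\frac12T\times\frac12(1-\epsilon)\kappa Y$ into $K$. Proposition \ref{product} gives $\cin(K)\geq(1-\epsilon)\kappa/2=(1-\epsilon)c/20$ for every $\epsilon$.
\end{proof}

\section{Isotropic subspaces in general position}
\label{isotropicsec}

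In this section and the next one, $\langle\cdot,\cdot\rangle$ is the scalar product of Propositions \ref{mainprop1} and \ref{mainprop2}, and $|\cdot|$ is its norm. The linear isomorphism $\Omega$ is defined by
\[
\omega_0(z,v)=\langle z,\Omega v\rangle,\qquad\mbox{so that}\quad|v|_K=h_K(\Omega v).
\]
For a bounded set $S$ we write $w(S):=\E\sup_{\eta\in S}\langle g,\eta\rangle$. If $0\in S$, then comparison with a segment gives
\begin{equation}
\label{radius}
|\eta|\leq\sqrt{2\pi}\,w(S)\qquad\forall\,\eta\in S .
\end{equation}
We use two standard Gaussian estimates, see \cite[Sections 7.4 and 8.7]{ver18}. Sudakov's inequality says that a $t$-separated subset of $S$ has at most $\exp(Cw(S)^2/t^2)$ elements. Chevet's inequality says that if $S$ lies in the ball of radius $t$ about $0$ and $g_1,\dots,g_k$ are independent copies of $g$, then
\begin{equation}
\label{chevet}
\E\sup_{\eta\in S}\Bigl(\sum_{i=1}^k\langle g_i,\eta\rangle^2\Bigr)^{1/2}\leq C\bigl(w(S)+t\sqrt k\bigr).
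\end{equation}

If $E$ were not required to be isotropic, Proposition \ref{mainprop1} would hold with $G=\{0\}$. That is the low $M^*$-estimate of V.~Milman and of Pajor and Tomczak-Jaegermann \cite{pt86}. The singular values of $\Omega$ are arbitrary, however, so an isotropic subspace may be forced to be almost orthogonal to certain directions. The subspace $G$ absorbs these directions.

\begin{proof}[Proof of Proposition \ref{mainprop1}]
Set $S:=-K^\circ$, so that $w(S)=w(K^\circ)$. By homogeneity, it is enough to find $E$ and $G$ with
\[
\dist(\eta,G)\leq Cw(S)/\sqrt k\qquad\forall\,\eta\in S\cap E^\perp.
\]
For $k\leq2$ we take $E=G=\{0\}$ and use (\ref{radius}). Assume $k\geq3$.

Define recursively $e_i:=P_ig_i$, where $P_i$ is the orthogonal projection onto the orthogonal complement of $\Omega e_1,\dots,\Omega e_{i-1}$. Then $\omega_0(e_i,e_j)=0$ for all $i,j$. Set
\[
E:=\mathrm{span}(e_1,\dots,e_k),\qquad G:=\Omega E,\qquad Q(\eta):=\Bigl(\sum_{i=1}^k\langle e_i,\eta\rangle^2\Bigr)^{1/2}.
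\]
The seminorm $Q$ vanishes on $E^\perp$.

Fix a vector $\eta$. We have $\langle e_i,\eta\rangle=|P_i\eta|\,\chi_i$, where $\chi_i$ is the component of $g_i$ along a unit vector which depends only on $g_1,\dots,g_{i-1}$. So the $\chi_i$ are independent standard Gaussian variables. Moreover $|P_i\eta|\geq\dist(\eta,G)$. The Chernoff bound $\Prob(\sum_i\chi_i^2\leq k/4)\leq(e^{3/4}/4)^{k/2}$ shows that
\begin{equation}
\label{lowerQ}
Q(\eta)\geq\tfrac12\sqrt k\;\dist(\eta,G)
\end{equation}
with probability at least $1-e^{-3k/10}$. By Sudakov's inequality, for a suitable $t=Cw(S)/\sqrt k$ there is a $t$-dense subset $\mathcal N\subset S$ with at most $e^{k/20}$ elements. Then (\ref{lowerQ}) holds for all $\eta\in\mathcal N$ with probability at least $1-e^{-k/4}>1/2$.

Let $\Psi$ be the supremum of $Q$ on $S':=(S-S)\cap\{|\eta|\leq t\}$. It is a convex function of $(e_1,\dots,e_k)$. Take further independent copies $\tilde g_i$ of $g$ and set $g_i':=e_i+(I-P_i)\tilde g_i$. Conditionally on all $g_j,\tilde g_j$ with $j<i$, the vector $g_i'$ is standard Gaussian. So the $g_i'$ are independent copies of $g$. Their conditional expectations given $g_1,\dots,g_k$ are the $e_i$. By Jensen's inequality, (\ref{chevet}) and $w(S')\leq2w(S)$,
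\[
\E\,\Psi(e_1,\dots,e_k)\leq\E\,\Psi(g_1',\dots,g_k')\leq Cw(S).
\]
By Markov's inequality, there is an outcome for which $\Psi\leq Cw(S)$ and (\ref{lowerQ}) holds on $\mathcal N$.

Given $\eta\in S\cap E^\perp$, choose $\eta_0\in\mathcal N$ with $|\eta-\eta_0|\leq t$. Then $Q(\eta_0)=Q(\eta_0-\eta)\leq\Psi$, and hence
\[
\dist(\eta,G)\leq t+2\Psi/\sqrt k\leq Cw(S)/\sqrt k .\qedhere
\]
\end{proof}

\section{The cost of a symmetric projection}
\label{costsec}

The proof of Proposition \ref{mainprop2} needs the following estimate for sums of independent vectors, which we prove in Appendix \ref{appsampling}. Gradients and transposes refer to $\langle\cdot,\cdot\rangle$.

\begin{lem}
\label{sampling}
Let $K\subset\R^{2n}$ be a convex body with the origin in its interior, and let $\tau\geq1$ and $\lambda>0$ satisfy $\lambda\,w(K)^2\leq\tau$. Let $\eta$ be a random vector with finitely many values. Set $\Sigma:=\E\,\eta\eta^T$ and assume that
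\[
\langle(\Sigma+\lambda I)^{-1}\eta,\eta\rangle\leq\tau\quad\mbox{almost surely},\qquad\E\,|\langle\eta,z\rangle|\leq2\quad\forall\,z\in K .
\]
If $m\geq11\,\tau\log(2n\tau)$ and $\eta_1,\dots,\eta_m$ are independent copies of $\eta$, then
\[
\E\,h_K(\eta_1+\dots+\eta_m)^2\leq Cm^2 .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{mainprop2}]
Let $c_*$ be the supremum of $\cehz(K(E,z_0))$ over $z_0\in\frac12K$. It is positive and finite, and it suffices to show that $\cehz(K)\leq Cm_0\log(2nm_0)\,c_*$.

\medskip

\noindent\emph{Step 1: a family of polygons that is short for every center.} By a marked polygon we mean a closed polygon together with two affine functions $f_e,q_e$ for each edge $e$, such that the edge vector $v_e$ satisfies
\begin{equation}
\label{marked}
\Omega v_e=\nabla f_e-\nabla q_e,\qquad\nabla f_e\in E^\perp,\qquad f_e,q_e\geq0\mbox{ on }K .
\end{equation}
Its cost is the affine function $\sum_e(f_e+q_e)$.

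Let $z_0$ be an interior point of $K$. The interiors of $K$ and $2z_0-K+E$ meet, so the support function of their intersection is an infimal convolution:
\[
h_{K(E,z_0)}(\zeta)=\min_{\eta\in E^\perp}\bigl(h_K(\zeta-\eta)+h_K(-\eta)+2\langle z_0,\eta\rangle\bigr).
\]
Given a closed polygon $\gamma$, choose a minimizer $\eta_e$ for each $\zeta_e=\Omega v_e$ and set
\[
f_e(z):=h_K(-\eta_e)+\langle z,\eta_e\rangle,\qquad q_e(z):=h_K(\zeta_e-\eta_e)-\langle z,\zeta_e-\eta_e\rangle .
\]
This is a marking of $\gamma$. Since $\sum_e\zeta_e=0$, its cost at $z_0$ equals $\ell_{K(E,z_0)}(\gamma)$.

Let $\mathcal C$ be the convex hull of the costs of all marked polygons of action $1$. By (\ref{clarke}), $\inf_{\Lambda\in\mathcal C}\Lambda(z_0)\leq2\sqrt{c_*}$ for every $z_0\in\frac12K$. The minimax theorem \cite{sio58}, applied to the convex set $\mathcal C$ and the compact convex set $\frac12K$, gives a single $\Lambda\in\mathcal C$ with $\Lambda\leq4\sqrt{c_*}$ on $\frac12K$. As $\Lambda(0)\geq0$, we have $\Lambda\leq8\sqrt{c_*}$ on $K$.

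After rescaling, we obtain finitely many marked polygons $\gamma_j$ and positive numbers $p_j$ with sum $1$ such that
\begin{equation}
\label{mixture}
A(\gamma_j)=A_0:=\frac1{64c_*},\qquad\sum_ep_e\bigl(f_e(z)+q_e(z)\bigr)\leq1\qquad\forall\,z\in K .
\end{equation}
From now on $e$ runs over the edges of all these polygons, and $p_e:=p_j$ if $e$ belongs to $\gamma_j$. Set $\eta_e:=\nabla f_e$ and $b_e:=f_e(0)+q_e(0)$. If $b_e=0$, then $f_e$, $q_e$ and $v_e$ vanish, and we discard $e$. By (\ref{marked}), (\ref{mixture}) and the hypothesis on $G$,
\begin{equation}
\label{edges}
\sum_ep_eb_e\leq1,\qquad\dist(\eta_e,G)\leq\rho\,b_e,\qquad h_K(-\nabla q_e)\leq b_e,
\end{equation}
and, since $|\langle\eta_e,z\rangle|\leq f_e(z)+f_e(0)$ on $K$,
\begin{equation}
\label{L1}
\sum_ep_e|\langle\eta_e,z\rangle|\leq2\qquad\forall\,z\in K .
\end{equation}

\medskip

\noindent\emph{Step 2: weights.} We use a regularized form of Lewis' change of density \cite{lew78}. Set $\lambda_0:=\rho^2/m_0$. For a positive definite symmetric operator $H$ let
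\[
\theta_e(H):=\bigl(b_e^2+\langle H\eta_e,\eta_e\rangle/m_0\bigr)^{1/2}.
\]
The smooth function
\[
H\mapsto\log\det H-\lambda_0\,\tr H-2m_0\sum_ep_e\theta_e(H)
\]
tends to $-\infty$ as $H$ leaves every compact set of positive definite operators. We fix a maximum point $H$ and write $\theta_e=\theta_e(H)$. The equation for a critical point is
\[
H=(\Sigma_0+\lambda_0I)^{-1},\qquad\mbox{where}\quad\Sigma_0:=\sum_e\frac{p_e}{\theta_e}\,\eta_e\eta_e^T .
\]
The symmetric operator $H\Sigma_0$ is bounded above both by $I$ and by $\Sigma_0/\lambda_0$. We compute its trace in an orthonormal basis adapted to $G\oplus G^\perp$. By (\ref{edges}) and $b_e\leq\theta_e$,
\[
\tr(H\Sigma_0)\leq\dim G+\frac1{\lambda_0}\sum_e\frac{p_e}{\theta_e}\,\dist(\eta_e,G)^2\leq\dim G+\frac{\rho^2}{\lambda_0}\leq2m_0 .
\]
Therefore the total weight satisfies
\begin{equation}
\label{total}
W:=\sum_ep_e\theta_e=\sum_ep_e\frac{b_e^2}{\theta_e}+\frac{\tr(H\Sigma_0)}{m_0}\leq3 .
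\end{equation}

Let $e$ be a random edge, chosen with probability $p_e\theta_e/W$, and let $\eta:=W\eta_e/\theta_e$. We claim that $\eta$ satisfies the hypotheses of Lemma \ref{sampling} with $\lambda:=W\lambda_0$ and $\tau:=3m_0$. Indeed, $\E\,\eta\eta^T=W\Sigma_0$, and
\[
\langle(W\Sigma_0+\lambda I)^{-1}\eta,\eta\rangle=\frac{W\langle H\eta_e,\eta_e\rangle}{\theta_e^2}\leq Wm_0\leq\tau,\qquad\lambda\,w(K)^2\leq\frac{3\rho^2w(K)^2}{m_0}\leq\tau .
\]
The bound $\E\,|\langle\eta,z\rangle|\leq2$ is (\ref{L1}).

\medskip

\noindent\emph{Step 3: superposition.} Let $W_j$ be the sum of the weights $\theta_e$ of the edges of $\gamma_j$, so that $W=\sum_jp_jW_j$. We define a random closed curve $\gamma:\R/\Z\to\R^{2n}$ as follows. Choose $j$ with probability $p_jW_j/W$. Parametrize the polygon $(W/W_j)\gamma_j$ so that the edge $e$ is traversed with velocity $Wv_e/\theta_e$ in time $\theta_e/W_j$. Finally, shift the parameter by an independent uniformly distributed amount.

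At each fixed time $t$, the edge being traversed is $e$ with probability $p_e\theta_e/W$, and $\E\,\gamma'(t)=0$. By the convexity of $s\mapsto1/s$,
\[
\E\,A(\gamma)=A_0\sum_jp_j\frac W{W_j}\geq A_0 .
\]

Let $m:=\lceil11\,\tau\log(2n\tau)\rceil$, and let $\Gamma=\gamma^1+\dots+\gamma^m$ be the pointwise sum of $m$ independent copies of $\gamma$. For $i\neq l$ the term $\omega_0(\gamma^i(t),(\gamma^l)'(t))$ has zero mean. Hence
\begin{equation}
\label{area}
\E\,A(\Gamma)\geq mA_0 .
\end{equation}
On the edge $e$, (\ref{marked}) gives $\Omega\gamma'=W\eta_e/\theta_e-W\nabla q_e/\theta_e$. By (\ref{edges}) and (\ref{total}), $h_K(-W\nabla q_e/\theta_e)\leq3$. So at each fixed time
\[
0\leq|\Gamma'(t)|_K\leq3m+h_K\bigl(\eta^1(t)+\dots+\eta^m(t)\bigr),
\]
where the $\eta^i(t)$ are independent copies of the vector $\eta$ from Step 2. By Lemma \ref{sampling},
\[
\E\,\ell_K(\Gamma)^2\leq\int_0^1\E\,|\Gamma'(t)|_K^2\,\di t\leq Cm^2 .
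\]
Together with (\ref{isop}) and (\ref{area}), this yields $mA_0\leq Cm^2/\cehz(K)$. We conclude that
\[
\cehz(K)\leq Cm\,c_*\leq Cm_0\log(2nm_0)\,c_* .\qedhere
\]
\end{proof}

\section{The sublinear bound}
\label{finalsec}

The last ingredient is the $MM^*$-estimate for convex bodies that need not be symmetric. It is the product of the mean width bound of E.~Milman \cite{mil15} and the dual bound of Bizeul and Klartag \cite{bk25}, both of which concern the isotropic position.

\begin{thm}[\cite{mil15,bk25}]
\label{MM}
There is a universal constant $\alpha_0$ with the following property. For every convex body $K\subset\R^N$ with centroid at the origin, there is a scalar product on $\R^N$ for which
\[
w(K)\,w(K^\circ)\leq CN\log^{\alpha_0}(N+1).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main1}]
Move the centroid of $K$ to the origin and take the scalar product of Theorem \ref{MM}, with $\alpha_0\geq0$. Let $E$ and $G$ be given by Proposition \ref{mainprop1} with $k=\lceil n^{2/3}\rceil$. Then Proposition \ref{mainprop2} applies with $\rho=Cw(K^\circ)/\sqrt k$, and
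\[
m_0\leq1+k+C\,\frac{w(K)w(K^\circ)}{\sqrt k}\leq Cn^{2/3}\log^{\alpha_0}(2n).
\]
We obtain a convex body $K'=K(E,z_0)\subset K$ with
\[
\cehz(K)\leq Cn^{2/3}\log^{\alpha_0+1}(2n)\;\cehz(K').
\]
Let $L$ be a Lagrangian subspace containing the isotropic subspace $E$. Since $K'+E$ is centrally symmetric, so is the image of $K'$ in $\R^{2n}/L$. Theorem \ref{main2} gives
\[
\cehz(K')\leq20\,\cin(K')\leq20\,\cin(K).
\]
Lemma \ref{loglem} completes the proof, with $\alpha=\alpha_0+2$.
\end{proof}

\begin{rem}
Sublinearity does not depend on the full strength of Theorem \ref{MM}. Rudelson's earlier estimate \cite{rud00} gives $w(K)w(K^\circ)\leq CN^{4/3}$ up to logarithms, for a suitable origin and scalar product. With this bound and $k=\lceil n^{8/9}\rceil$, the same proof gives Theorem \ref{main1} with the exponent $8/9$.
\end{rem}

We finish with the second application from the Introduction. Its proof adapts the volume ratio argument of Szarek \cite{sza78} to Lagrangian subspaces.

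\begin{proof}[Proof of Corollary \ref{cor2}]
We use the standard scalar product. By scaling, we may assume $R=1$. Set $c:=\cehz(K)$ and put the origin at the Santal\'o point of $K$, so that $K\subset2\overline{B^{2n}}$. By \cite{amo08} we have $\vol(K)\geq(c/C)^n\vol(B^{2n})$. The Blaschke--Santal\'o inequality then gives
\[
\int_{S^{2n-1}}h_K^{-2n}\,\di\sigma=\frac{\vol(K^\circ)}{\vol(B^{2n})}\leq(C/c)^n,
\]
where $\sigma$ is the uniform probability measure. Averaging over the unitary group, we find a Lagrangian subspace $L'$ on whose unit sphere the mean of $h_K^{-2n}$ is at most $(C/c)^n$.

Let $r\leq2$ be the minimum of $h_K$ on this sphere. Since $h_K$ is $2$-Lipschitz, $h_K\leq2r$ on a cap of radius $r/2$. The sphere can be covered by at most $(1+4/r)^n$ such caps, so this cap has measure at least $(r/6)^n$. Hence $(r/6)^n(2r)^{-2n}\leq(C/c)^n$, that is, $r\geq c/C$.

The orthogonal complement $L$ of $L'$ is Lagrangian. The projection of $K$ along $L$ onto $L'$ lies between the centered balls of radii $r$ and $2$. It follows that $K(L,0)\supset\frac r2K$. By Theorem \ref{main2},
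\[
20\,\cin(K)\geq\cehz(K(L,0))\geq r^2c/4\geq c^3/C .\qedhere
\]
\end{proof}

\appendix

\section{Appendix: The sampling estimate}
\label{appsampling}

Here we prove Lemma \ref{sampling}. The argument follows the sampling of subspaces of $L^1$ by Lewis weights, see \cite{tal90} and \cite{cp15}. The regularization by $\lambda$ produces an additional term, which we control by $w(K)$.

Set $H:=(\Sigma+\lambda I)^{-1}$ and $w:=w(K)$. The function $h_K^2$ is convex, and $h_K(\E\,\eta)\leq2$. Let $\epsilon_j$ be independent random signs and $v:=\sum_j\epsilon_j\eta_j$. Symmetrization gives
\[
\E\,h_K\Bigl(\sum_j\eta_j\Bigr)^2\leq8m^2+2\,\E\,h_K\Bigl(\sum_j(\eta_j-\E\,\eta)\Bigr)^2\leq8m^2+8\,\E\,h_K(v)^2 .
\]
Since $v=\Sigma Hv+\lambda Hv$, it is enough to bound both $\E\,h_K(\Sigma Hv)^2$ and $\E\,h_K(\lambda Hv)^2$ by $Cm^2$.

\subsection{The first term}

For $z\in K$, let $M$ be the essential supremum of $|\langle\eta,z\rangle|$. By the Cauchy--Schwarz inequality, the hypotheses and (\ref{radius}),
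\[
M^2\leq\tau\langle(\Sigma+\lambda I)z,z\rangle\leq\tau(2M+2\pi\lambda w^2)\leq2\tau M+2\pi\tau^2 .
\]
So $M\leq5\tau$.

Let $\eta'$ be a further independent copy of $\eta$, and write $\E'$ and $\Prob'$ for expectation and probability with respect to $\eta'$ alone. Set
\[
\phi:=\langle\eta',Hv\rangle=\sum_j\epsilon_j\langle\eta',H\eta_j\rangle .
\]
Each summand is at most $\tau$ in absolute value, so $|\phi|\leq m\tau$. Therefore
\[
h_K(\Sigma Hv)=\max_{z\in K}\E'\bigl[\phi\,\langle\eta',z\rangle\bigr]\leq2m+5\tau^2m\;\Prob'(|\phi|>m).
\]
For fixed $\eta'$, the summands of $\phi$ are independent and centered, and their total variance is $m\langle H\Sigma H\eta',\eta'\rangle\leq m\tau$. By Bernstein's inequality \cite[Section 2.8]{ver18} and the assumption on $m$,
\[
\Prob(|\phi|>m)\leq2\exp\Bigl(-\frac{3m}{8\tau}\Bigr)\leq2\tau^{-4}.
\]
Hence $\E\,h_K(\Sigma Hv)^2\leq8m^2+50\,\tau^4m^2\,\Prob(|\phi|>m)\leq Cm^2$.

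\subsection{The second term}

Set $u_j:=\lambda H\eta_j$ and $B:=\sum_ju_ju_j^T$. Since $\lambda H\leq I$ and $H\Sigma H\leq H$, we have
\[
|u_j|^2\leq\lambda\tau,\qquad\E\,u_ju_j^T=\lambda^2H\Sigma H\leq\lambda I .
\]
The matrix Chernoff bound \cite[Theorem 5.1.1]{tro15} says that a sum $B$ of independent positive semi-definite operators on $\R^N$, each of norm at most $b$, satisfies $\E\|B\|\leq(e-1)\|\E B\|+b\log N$. In our case,
\[
\E\|B\|\leq2m\lambda+\lambda\tau\log(2n)\leq3m\lambda .
\]

Now fix the vectors $u_j$. By Jensen's inequality, replacing the signs in $\lambda Hv=\sum_j\epsilon_ju_j$ with independent standard Gaussian variables gives an upper bound for the mean of $h_K^2$, up to the factor $\pi/2$. The resulting Gaussian vector has covariance $B\leq\|B\|I$. Adding an independent Gaussian vector of covariance $\|B\|I-B$ and using Jensen's inequality again, we find
\[
\E_\epsilon\,h_K(\lambda Hv)^2\leq\frac\pi2\,\|B\|\;\E\,h_K(g)^2 .
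\]
By (\ref{radius}), $h_K$ is $\sqrt{2\pi}\,w$-Lipschitz, so the Gaussian Poincar\'e inequality gives $\E\,h_K(g)^2\leq(1+2\pi)w^2$. Taking the expectation over the $u_j$, we conclude that
\[
\E\,h_K(\lambda Hv)^2\leq Cm\lambda w^2\leq Cm\tau\leq Cm^2 .
\]
This proves Lemma \ref{sampling}.\hfill\qed

\end{document}
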